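\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,hyperref}
\usepackage[british]{babel}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\Var{\operatorname{Var}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cV{\mathcal{V}}
\def\cC{\mathcal{C}}
\def\cN{\mathcal{N}}
\def\cG{\mathcal{G}}
\def\cpty{\mathrm{Cap}}
\def\esc{\mathrm{es}}
\def\eps{\varepsilon}

\title{Fluctuations of the vacant set and of its giant component for random walk on a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lazy random walk is run on $(\Z/N\Z)^d$, $d\ge3$, for time $2uN^d$, so that its trace is locally a random interlacement at level $u$. We prove limit theorems for the number of unvisited sites, for every $u>0$, and for the volume of the giant vacant component, throughout the supercritical phase. For $d=3$ the normalisation is $N^2$ and the limit is a multiple of a non-Gaussian variable, the Wick square of the free field on the continuum torus. For $d=4$ the normalisation is $N^2\sqrt{\log N}$ and the limit is Gaussian. In both cases the coefficient is given by the second derivative of the limiting density. For $d\ge5$ the fluctuations are Gaussian of order $N^{d/2}$. In every dimension, the spatial fluctuations of both sets converge to the Gaussian free field.
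\end{abstract}

\section{Introduction}

Seen from a typical site, the trace of a random walk run on $\T_N=(\Z/N\Z)^d$, $d\ge3$, for a time of order $N^d$ looks like the random interlacement of Sznitman \cite{Sz10}. This was proved by Windisch \cite{Wi} and extended to macroscopic boxes in \cite{CT}. J\'arai and Sun \cite{JS} proved it for the projection of a walk on $\Z^d$ that is stopped on leaving a large cube. Results of this kind identify volumes to first order. Here we find the fluctuations around the first order. We state the results first, and then explain where the questions come from.

Let $(Y_t)_{t\ge0}$ be the lazy simple random walk on $\T_N$, with holding probability $1/2$ and uniform starting point. Fix $u>0$ and put $T=\lfloor 2uN^d\rfloor$. The \emph{vacant set} is
\[ \cV_N=\T_N\setminus\{Y_t:0\le t<T\}, \]
and $\cC_N$ denotes a largest connected component of $\cV_N$. The local limit of $\cV_N$ is the vacant set $\cV^u\subset\Z^d$ of random interlacements, whose law is given by $\P[K\subset\cV^u]=e^{-u\cpty(K)}$ for finite $K$. Let $\theta(u)$ be the probability that the origin $o$ lies in an infinite component of $\cV^u$. The critical level $u_*=\inf\{u:\theta(u)=0\}$ is positive and finite \cite{Sz10,SS}.

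We treat the following two cases together:
\begin{itemize}
\item[(V)] $W_N=\cV_N$, $\;m(v)=e^{-v\cpty(\{o\})}$ and $0<u<\infty$;
\item[(G)] $W_N=\cC_N$, $\;m(v)=\theta(v)$ and $0<u<u_*$.
\end{itemize}
Let $\xi$ and $\xi_k$, $k\in\Z^d\setminus\{o\}$, be independent standard normal variables. We write $|k|$ for the Euclidean norm and $\Rightarrow$ for convergence in law as $N\to\infty$.

\begin{theorem}\label{thm:main}
In both cases $m$ is infinitely differentiable near $u$, $N^{-d}\E|W_N|\to m(u)$, and the following hold.\\
(i) If $d=3$, then
\[ \frac{|W_N|-\E|W_N|}{N^2}\ \Rightarrow\ \frac{3u\,m''(u)}{2\pi^2}\sum_{k\in\Z^3\setminus\{o\}}\frac{\xi_k^2-1}{|k|^2}. \]
(ii) If $d=4$, then
\[ \frac{|W_N|-\E|W_N|}{N^2\sqrt{\log N}}\ \Rightarrow\ \frac{4u\,m''(u)}{\pi}\,\xi. \]
(iii) If $d\ge5$, then $cN^d\le\Var|W_N|\le CN^d$ for large $N$, and
\[ \frac{|W_N|-\E|W_N|}{\sqrt{\Var|W_N|}}\ \Rightarrow\ \xi. \]
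In (i) and (ii) the variances converge as well.
\end{theorem}

The series in (i) converges in $L^2$. Its third cumulant is $8\sum|k|^{-6}$, so it is not Gaussian. In case (V) we have $m''>0$, and all three limits are non-degenerate. In case (G) the limits in (i) and (ii) vanish at zeros of $\theta''$. We prove nothing about the set of such zeros.

Our second result describes how $W_N$ is spread over the torus. Put
\[ e_k(x)=\cos(2\pi k\cdot x/N)+\sin(2\pi k\cdot x/N). \]

\begin{theorem}\label{thm:field}
Let $d\ge3$. In both cases, jointly for any finitely many $k\in\Z^d\setminus\{o\}$,
\[ N^{-(d+2)/2}\sum_{x\in W_N}e_k(x)\ \Rightarrow\ \frac{\sqrt{ud}\;m'(u)}{\pi|k|}\,\xi_k. \]
For $d=3$ this holds jointly with Theorem \ref{thm:main}(i), with the same variables $\xi_k$.
\end{theorem}

These limits are never degenerate, since $\theta'<0$ on $(0,u_*)$ \cite{Sz19,GRS}. They are the Fourier coefficients of $\sqrt{2u}\,m'(u)\phi$, where $\phi$ is the zero-average Gaussian free field on $(\mathbb R/\Z)^d$ with covariance $(-\frac1{2d}\Delta)^{-1}$. The limit in Theorem \ref{thm:main}(i) is $u\,m''(u)\int:\!\phi^2\!:$.

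The two cases have different origins. In \cite{JS} the projection to the torus is a hash function for storing a random walk path, and the question is how evenly the path fills the table. In case (V), Theorem \ref{thm:main} concerns the number of empty cells, and Theorem \ref{thm:field} measures the unevenness. We use a deterministic time because, for the stopped walk, the randomness of the exit time already changes volumes by order $N^d$. Dey and Kim \cite{DK} computed the variance of $|\cV_N|$ and found the three orders $N^4$, $N^4\log N$ and $N^d$. We know of no earlier limit law for $|\cV_N|$.

The giant component was first studied by Benjamini and Sznitman \cite{BS}. Teixeira and Windisch \cite{TW} obtained its density under a local uniqueness hypothesis. Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST} showed that it disappears at $u_*$. Goswami, Rodriguez and Shulzhenko \cite{GRS} then proved local uniqueness for $\cV^u$ at all $u<u_*$, which by \cite{Sz19} implies that $\theta$ is $C^1$ there. We use \cite{DGRST,GRS} as inputs. To our knowledge, the fluctuations of $|\cC_N|$ had not been identified for any $d$ or $u$.

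The results can be guessed as follows. At large scales the local level of the interlacement is not $u$ but $u+\sqrt{2u}\,N^{1-d/2}\phi$. Expand $m$ at this level in a Taylor series. The linear term gives Theorem \ref{thm:field}. It contributes nothing to the volume, because the total time is fixed. The quadratic term contributes $N^2$, which competes with local noise of order $N^{d/2}$. For functionals of Gaussian fields this mechanism is classical \cite{DM}, and McAuley and Muirhead \cite{MM} found it in cluster counts of the free field.

A single random walk has no such chaos expansion, and our main task is to replace it. As in \cite{JS}, we cut the walk into stretches that are slightly longer than the mixing time. We show that the joint effect of two stretches at two distant sites factorises, and that each site contributes a factor proportional to $m''(u)$. Hence an observable with $m''(u)=0$ has a small variance. For $d=3,4$, subtracting a multiple of the squared occupation time then reduces every observable to one explicit quadratic form.

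\emph{Possible generalisations.}\\
(1) The proof covers all the regular observables of Section \ref{ssec:ri}, for example the number of sites visited exactly $j$ times. For $d\ge5$ the lower bound on the variance has to be checked in each case.\\
(2) We expect analogous results for the stopped walk of \cite{JS} after centring at the exit time, but we do not prove them. Case (G) at $u=u_*$ is outside the reach of our method.

\emph{A note on constants.} The letters $C,c$ stand for positive finite constants whose values vary. They may depend on $d$, $u$ and the observable considered, but not on $N$, which is always taken large.

Section \ref{sec:prelim} collects notation and known results, and states four key propositions. Section \ref{sec:main} deduces the theorems from them, and Section \ref{sec:proofs} proves them.

\section{Preliminaries}\label{sec:prelim}

\subsection{Some notation}

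We write $\P$ for the stationary walk and $\P_z$ for the walk started at $z$. A quantity is \emph{negligible} if it is $O(N^{-p})$ for every $p$. We also use the following notation.
\begin{itemize}
\item $\|x\|$ is the larger of $1$ and the $\ell^\infty$-distance from $x$ to $o$. The closed $\ell^\infty$-ball of radius $s$ around $x$ is $B_s(x)$, and $B_s=B_s(o)$.
\item $r=\lfloor e^{\sqrt{\log N}}\rfloor$. Thus $r=N^{o(1)}$, while $e^{-r^c}$ is negligible.
\item $n=rN^2$, $\rho=n/N^d$, $S=\lfloor T/n\rfloor$ and $g(x)=\|x\|^{2-d}+\rho$. Note that $S\rho\le2u$.
\item The \emph{stretches} are $I_i=[t_{i-1},t_i)$, $1\le i\le S$, where $t_i=in$ for $i<S$ and $t_S=T$. Stretches with other indices are empty.
\item $\ell_I(x)=\#\{t\in I:Y_t=x\}$ is the occupation field of a set $I$ of times. We put $\ell_i=\ell_{I_i}$ and $\ell=\ell_{[0,T)}$.
\item For a field $\alpha\ge0$, $\cN_s(\alpha)$ is the set of $x$ such that $\alpha$ is not identically zero on $B_s(x)$. When $s$ is understood, $\alpha^x$ is the restriction of $\alpha(x+\cdot)$ to $B_s$.
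\item $D_\alpha F(\omega)=F(\omega+\alpha)-F(\omega)$ for a function $F$ of a field $\omega$.
\end{itemize}

\subsection{Some auxiliary results on random walk}

Let $p_t(x)=\P_o[Y_t=x]$ on $\T_N$. Summing the Gaussian bounds of \cite[Theorem 5.1]{HS} over the copies of $x$ in $\Z^d$ gives, for $t\ge1$ and neighbours $x,x'$,
\[ p_t(x)+\sqrt t\,|p_t(x)-p_t(x')|\le Ct^{-d/2}e^{-c\|x\|^2/t}+CN^{-d}. \]
It follows that, for $h\ge1$,
\begin{equation}\label{e:green}
\begin{gathered}
\sum_{t\le10n}p_t(x)\le Cg(x),\qquad \sum_{t\le10n}|p_t(x)-p_t(x')|\le\frac{Cg(x)}{\|x\|},\\
\sum_{h\le t\le10n}\max p_t\le C(h^{-1/2}+\rho).
\end{gathered}
\end{equation}
By a union bound over times and sites, an interval $I$ of length at most $10n$ satisfies
\begin{equation}\label{e:hit}
\P[x\in\cN_s(\ell_I)]\le Cs^d\rho,\qquad \P[x,y\in\cN_s(\ell_I)]\le Cs^C\rho\,g(x-y).
\end{equation}
Since $\sum_{t<T}\max p_t\le C$, we have $\E\,\ell(x)^q\le q!\,C^q$ for all integers $q\ge1$. Hence
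\begin{equation}\label{e:max}
\P[\max\ell>r]\ \text{ is negligible.}
\end{equation}

\begin{lemma}\label{lem:inter}
Put $\psi(a)=r^2a^{1/2}$ if $d=3$ and $\psi(a)=a^{1/4}$ if $d\ge4$. Let $I,J$ be disjoint intervals with $|I|\le a$ and $|I|,|J|\le10n$. Then for all $z\in\T_N$ and $s\ge1$,
\[ \Big\|\sum_x\ell_I(x)\ell_J(x+z)\Big\|_{L^2}\le C\psi(a),\qquad
\big\|\,|\cN_s(\ell_I)\cap\cN_s(\ell_J)|\,\big\|_{L^2}\le Cs^{2d}\psi(a). \]
\end{lemma}

\begin{proof}
We may take $a=|I|$. Condition on the last position in the earlier interval and the first position in the later one. The two pieces, the earlier one read backwards, are then independent walks. Let $G_I=\sum_{t<|I|}p_t$. If the piece indexed by $I$ starts at $y$, the conditional mean of $\ell_I(x)\ell_I(x+x')$ is at most
\[ \big(G_I(x-y)+G_I(x+x'-y)\big)G_I(x'). \]
Multiply by the same bound for $J$ and sum over $x,x'$. This bounds the first norm by $2\max G_I*G_J$, and
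\[ \max G_I*G_J\le\sum_{t<a}\sum_{t'<10n}\max p_{t+t'}\le C\sum_{t=1}^at^{1-d/2}+Ca\rho\le C\psi(a). \]
The second bound follows by summing over $z\in B_{2s}$ and multiplying by $|B_s|$.
\end{proof}

The spectral gap of the walk is of order $N^{-2}$, so $N^dp_t(x)-1$ is negligible for $t\ge n/2$. Let $\widetilde\P$ be the law under which $Y_{t_0},\dots,Y_{t_S}$ are independent and uniform, and are joined by independent random walk bridges. It is translation invariant, and $d\widetilde\P/d\P-1$ is uniformly negligible. Under $\widetilde\P$ the path is a function of independent variables $\zeta_0,\dots,\zeta_S$, where $\zeta_i$ consists of $Y_{t_i}$ and the randomness used for the $i$-th bridge. In this representation,
\begin{equation}\label{e:product}
\ell_i\text{ is a function of }\zeta_{i-1}\text{ and }\zeta_i.
\end{equation}
All our functionals of the path are bounded by a power of $N$, so their moments under $\P$ and $\widetilde\P$ differ negligibly. We pass between the two laws without comment.

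\subsection{Some auxiliary results on interlacements}\label{ssec:ri}

For the lazy walk on $\Z^d$ and $z\in B_s$, let $\esc_s(z)=\P_z[Y_t\notin B_s\text{ for all }t\ge1]$. The measure
\[ \nu_s=\sum_{z\in B_s}\esc_s(z)\,\P_z\big[\ell_{[0,\infty)}|_{B_s}\in\cdot\,\big] \]
has total mass $\frac12\cpty(B_s)$. Let $\lambda^v$ be the occupation field of the interlacement at level $v$, with lazy trajectories. Its zero set is $\cV^v$. Its restriction to $B_s$ is the sum of the points of a Poisson process with intensity $2v\nu_s$.

The next theorem is our only input from percolation theory. Parts (a) and (c) are \cite[Theorem 1.1]{GRS}. Part (b) is from \cite{DGRST} and is recalled in \cite[Section 1.1]{GRS}.

\begin{theorem}\label{thm:input}
For $0<v_0<u_*$ there are $C,c$ such that the following hold for all $y\in\Z^d$ and $s\ge1$.\\
(a) For each $v\le v_0$, the probability that $o$ and $y$ lie in the same finite component of $\cV^v$ is at most $Ce^{-\|y\|^c}$.\\
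(b) With probability at least $1-Ce^{-s^c}$, the set $\cV^{v_0}\cap B_s$ has a component of diameter at least $s/5$.\\
(c) With probability at least $1-Ce^{-s^c}$, simultaneously for all $v\le v_0$, any two components of $\cV^v\cap B_s$ of diameter at least $s/10$ are connected in $\cV^v\cap B_{2s}$.
\end{theorem}

A \emph{regular observable} is a sequence $f=(f^s)_{s\ge1}$ such that $f^s(\omega)$ depends only on $\omega|_{B_s}$ and
\[ |f^s|\le Cs^2,\qquad \P[f^{s+1}(\lambda^v)\ne f^s(\lambda^v)]\le Ce^{-s^c}, \]
uniformly for $v$ in a neighbourhood of $u$. Put $m_s(v)=\E f^s(\lambda^v)$, and call $m=\lim_s m_s$ the \emph{mean} of $f$. Regular observables form a vector space. We need four of them:
\begin{center}
\begin{tabular}{ll}
$f^s(\omega)$ & $m(v)$\\ \hline
$\mathbf 1\{\omega(o)=0\}$ & $e^{-v\cpty(\{o\})}$\\
$\mathbf 1\{o\text{ is connected to the inner boundary of $B_s$ in }\{\omega=0\}\}$ & $\theta(v)$\\
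$\omega(o)\wedge s$ & $2v$\\
$(\omega(o)\wedge s)^2$ & $4v^2+C_0v$
\end{tabular}
\end{center}
The first two correspond to cases (V) and (G). The second is regular for $u<u_*$ by Theorem \ref{thm:input}(a). The last two are regular because $\lambda^v(o)$ is a Poisson sum of geometric variables, which also gives their means.

\begin{lemma}\label{lem:smooth}
Let $f$ be regular and fix $j\ge1$. Uniformly for $v$ near $u$,
\begin{gather}
m_s^{(j)}(v)=2^j\int\E\,D_{\alpha_1}\cdots D_{\alpha_j}f^s(\lambda^v)\,\nu_s^{\otimes j}(d\alpha),\label{e:deriv}\\
\int\E\big|D_{\alpha_1}\cdots D_{\alpha_j}(f^{s+1}-f^s)(\lambda^v)\big|\,\nu_{s+1}^{\otimes j}(d\alpha)\le Ce^{-s^c}.\label{e:mecke}
\end{gather}
Consequently $m$ is infinitely differentiable near $u$, and $|m_s^{(j)}(u)-m^{(j)}(u)|\le Ce^{-s^c}$.
\end{lemma}

\begin{proof}
As a function of $v$, the field $\lambda^v|_{B_s}$ is a compound Poisson process with generator $2\int D_\alpha\,\nu_s(d\alpha)$. This gives \eqref{e:deriv}. Let $A=\{f^{s+1}\ne f^s\}$, and let $\Pi$ be the Poisson number of trajectories that meet $B_{s+1}$. For $0\le i\le j$, the Mecke formula and Cauchy--Schwarz give
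\[ (2v)^i\int\P[\lambda^v+\alpha_1+\dots+\alpha_i\in A]\,\nu_{s+1}^{\otimes i}(d\alpha)\le\E[\Pi^i;\lambda^v\in A]\le Cs^C\P[\lambda^v\in A]^{1/2}. \]
Expanding the differences yields \eqref{e:mecke}. Applying the generator to $f^{s+1}-f^s$ now gives $|m^{(j)}_{s+1}-m^{(j)}_s|\le Ce^{-s^c}$ near $u$, and the last statement follows.
\end{proof}

\subsection{Key propositions}

Given a regular observable $f$ and a field $\omega$ on $\T_N$, put
\[ f^s_x(\omega)=f^s(\omega(x+\cdot)),\qquad F(\omega)=\sum_{x\in\T_N}f_x^r(\omega),\qquad F=F(\ell). \]
The first proposition is the centre of the argument.

\begin{proposition}\label{prop:var}
Let $f$ be regular with mean $m$.\\
(i) If $m'(u)=0$, then $\Var\sum_x\chi(x)f_x^r(\ell)\le CN^{d+2-c}$ for all $\chi:\T_N\to[-2,2]$.\\
(ii) Suppose that $m''(u)=0$ or $d\ge5$. Then $\Var F\le CN^{4-c}$ if $d=3$, and $\Var F\le CN^d$ if $d\ge4$.
\end{proposition}

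The second treats the two functionals to which all others are reduced:
\[ \widehat\ell(k)=N^{-d/2}\sum_xe_k(x)\ell(x),\qquad Q=\sum_x\ell(x)^2. \]

\begin{proposition}\label{prop:quad}
For $d\ge3$ we have $\widehat\ell(k)/N\Rightarrow2\sqrt{ud}\,\xi_k/(\pi|k|)$, jointly in $k\ne o$. For $d=3$, jointly with this,
\[ \frac{Q-\E Q}{N^2}\Rightarrow\frac{12u}{\pi^2}\sum_{k\ne o}\frac{\xi_k^2-1}{|k|^2}. \]
For $d=4$ we have $(Q-\E Q)/(N^2\sqrt{\log N})\Rightarrow32u\,\xi/\pi$. In the last two limits the variances converge as well.
\end{proposition}

The third covers high dimensions.

\begin{proposition}\label{prop:clt}
Let $d\ge5$.\\
(i) If $f$ is regular and $\Var F\ge cN^d$, then $(F-\E F)/\sqrt{\Var F}\Rightarrow\xi$.\\
(ii) The observables of cases (V) and (G) satisfy $\Var F\ge cN^d$.
\end{proposition}

The last one says that membership of the giant component can be decided locally.

\begin{proposition}\label{prop:giant}
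Let $u<u_*$ and let $f$ be the observable of case (G). Outside an event of negligible probability, the symmetric difference of $\cC_N$ and $\{x:f^r_x(\ell)=1\}$ has at most $CN$ points.
\end{proposition}

\section{Proof of the main theorems assuming the key propositions}\label{sec:main}

Let $f$ be the observable of case (V) or (G). We may replace $W_N$ by $\{x:f^r_x(\ell)=1\}$. In case (V) the two sets are equal. In case (G), Proposition \ref{prop:giant} shows that the sums in both theorems change by $O(N)$ in $L^2$, which is small compared with every normalisation. Smoothness of $m$ is Lemma \ref{lem:smooth}. By Lemma \ref{lem:many}(i) below, $N^{-d}\E F=m_r(u)+o(1)\to m(u)$.

\begin{proof}[Proof of Theorem \ref{thm:field}]
The observable $f^s(\omega)-\frac12m'(u)(\omega(o)\wedge s)$ is regular, and its mean has zero derivative at $u$. By Proposition \ref{prop:var}(i) and \eqref{e:max}, the variable
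\[ \sum_xe_k(x)f^r_x(\ell)-\tfrac12m'(u)N^{d/2}\,\widehat\ell(k) \]
has variance $O(N^{d+2-c})$. It is centred, because $\sum_xe_k(x)=0$. The theorem follows from Proposition \ref{prop:quad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The observable $f^s(\omega)-\frac18m''(u)(\omega(o)\wedge s)^2$ is regular, and its mean has zero second derivative at $u$. By Proposition \ref{prop:var}(ii) and \eqref{e:max},
\[ \Var\big(F-\tfrac18m''(u)Q\big)=\begin{cases}O(N^{4-c})&\text{if }d=3,\\ O(N^4)&\text{if }d=4.\end{cases} \]
Proposition \ref{prop:quad} now gives (i) and (ii), the convergence of the variances, and the joint convergence stated in Theorem \ref{thm:field}. Part (iii) follows from Propositions \ref{prop:var}(ii) and \ref{prop:clt}.
\end{proof}

\section{Proofs of the key propositions}\label{sec:proofs}

\subsection{The walk near one or two sites}

We first describe what a few consecutive stretches leave in one or two small boxes. It is important that the errors are small relative to the probability of visiting the boxes.

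\begin{lemma}\label{lem:one}
Let $s\le r$ and let $I$ be an interval with $n\le|I|\le8n$.\\
(i) If $|\Phi|\le1$ and $\Phi(0)=0$, then
\[ \big|\E\Phi(\ell_I^x)-|I|N^{-d}\nu_s(\Phi)\big|\le C\rho N^{-c}. \]
(ii) Suppose that $R=\|x-y\|\ge400s^2$. There is a number $0\le w\le C\rho\,g(x-y)$ such that, whenever $|\Phi|\le1$ and $\Phi$ vanishes if either argument is zero,
\[ \big|\E\Phi(\ell_I^x,\ell_I^y)-w\,\nu_s^{\otimes2}(\Phi)\big|\le Cs^CR^{-c}\rho\,g(x-y). \]
\end{lemma}

\begin{proof}
We start with (ii). Put $h=\lfloor\sqrt R\rfloor$, so that $h+s\le R/10$, and write $g=g(x-y)$. Extend the walk to a stationary process indexed by $\Z$. Call $t$ an \emph{arrival} at $x$ if $Y_t\in B_s(x)$ and $Y_{t-h},\dots,Y_{t-1}\notin B_s(x)$. Define
\[ \Sigma=\sum_{t,t'\in I}\mathbf 1\{t\text{ is an arrival at }x,\ t'\text{ is an arrival at }y\}\,\Phi\big(\ell^x_{[t,t+h)},\ell^y_{[t',t'+h)}\big). \]
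Enlarge $I$ by $h$ on both sides. A \emph{defect} is one of the following tuples of times in the enlarged interval:
\begin{itemize}
\item two visits to one box at least $h$ apart, together with a visit to the other box;
\item a visit to each box, one of them within $h$ of an endpoint of $I$.
\end{itemize}
If both boxes are visited and there is no defect, the visits to each box all fall in $I$, within less than $h$ steps of a single arrival. So $\Sigma=\Phi(\ell_I^x,\ell_I^y)$ whenever there is no defect. Two arrivals at the same box are more than $h$ apart, so the number of non-zero terms of $\Sigma$ is at most $1+C\#\{\text{defects}\}$. Ordering the times of a defect and using \eqref{e:green}, we get
\[ \E\big|\Sigma-\Phi(\ell_I^x,\ell_I^y)\big|\le C\,\E\#\{\text{defects}\}\le Cs^C\rho g\,\big(h^{-1/2}+\rho+g+h/n\big). \]
The term $g$ comes from triples in which the visit to the other box is the middle one. The last bracket is $O(R^{-c})$.

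It remains to compute $\E\Sigma$. Arrivals at different boxes are at least $2h$ apart. By the Markov property and reversibility, the terms with $t<t'$ contribute $\sum_{a,b}U(b-a)\,(\kappa_a\otimes\kappa'_b)(\Phi)$, where
\begin{align*}
U(z)&=N^{-d}\sum_{t,t'\in I:\ t'\ge t+2h}p_{t'-t-2h}(z),\\
\kappa_a&=\sum_{z\in B_s(x)}\P_z[Y_1,\dots,Y_h\notin B_s(x)]\;\P_z[\ell^x_{[0,h)}\in\cdot\,,\,Y_h=a],\\
\kappa'_b&=\sum_{z\in B_s(y)}\P_z[Y_1,\dots,Y_h\notin B_s(y),\,Y_h=b]\;\P_z[\ell^y_{[0,h)}\in\cdot\,].
\end{align*}
Only $a\in B_{h+s}(x)$ and $b\in B_{h+s}(y)$ occur. For these, the gradient bound in \eqref{e:green} gives $|U(b-a)-U(y-x)|\le C\rho g\,h/R$. The measures $\sum_a\kappa_a$ and $\sum_b\kappa_b'$ coincide, and are the same on $\T_N$ as on $\Z^d$. They are within $Cs^Ch^{-1/2}$ of $\nu_s$ in total variation, since a walk on $\Z^d$ visits $B_s$ from time $h$ on with probability at most $Cs^dh^{-1/2}$. The terms with $t'<t$ are symmetric. This proves (ii) with $w=2U(y-x)$.

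For (i), take $h=\lfloor\sqrt N\rfloor$ and let $\Sigma$ be the sum over arrivals at $x$ only. A defect is now a pair of visits at least $h$ apart, or a visit within $h$ of an endpoint. The expected number of defects is at most $Cs^C\rho(h^{-1/2}+\rho+h/n)$, and $\E\Sigma=|I|N^{-d}\sum_a\kappa_a(\Phi)$. As $s\le N^{o(1)}$, this proves (i).
\end{proof}

Call $\omega$ a \emph{background} if it is the sum of the fields $\ell_i$ over a fixed set of indices that omits at most eight of $1,\dots,S$.

\begin{lemma}\label{lem:many}
Let $\omega$ be a background and $s\le r$.\\
(i) The total variation distance between $\omega^x$ and $\lambda^u|_{B_s}$ is at most $CN^{-c}$.\\
(ii) If $R=\|x-y\|\ge400s^2$, the total variation distance between $(\omega^x,\omega^y)$ and two independent copies of $\lambda^u|_{B_s}$ is at most $Cs^CR^{-c}$.
\end{lemma}

\begin{proof}
We use the Poisson approximation \cite[Theorem 2]{AGG}. It concerns indicators $X_a$, each independent of the family of those outside a neighbourhood $\mathsf B_a\ni a$. It states that $(X_a)$ is within $C(b_1+b_2)$ in total variation of independent Poisson variables with the same means, where
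\[ b_1=\sum_a\sum_{b\in\mathsf B_a}\E X_a\,\E X_b,\qquad b_2=\sum_a\sum_{b\in\mathsf B_a\setminus\{a\}}\E[X_aX_b]. \]
For (ii), take the indicators $\mathbf 1\{\ell_i^z=\alpha\}$ with $z\in\{x,y\}$ and $\alpha\ne0$. By \eqref{e:product}, we may declare two of them neighbours when their indices $i$ differ by at most one. Then \eqref{e:hit} and Lemma \ref{lem:inter} give
\[ b_1\le Cs^CS\rho^2,\qquad b_2\le Cs^CS\big(\rho\,g(x-y)+\psi(n)N^{-d}\big). \]
The last term accounts, by translation invariance, for two adjacent stretches visiting the same box. Both bounds are at most $Cs^CR^{-c}$.

So $\omega^x$ and $\omega^y$ are close to the sums of the points of two independent Poisson processes. By Lemma \ref{lem:one}(i), their intensities are within $CN^{-c}$ of $2u\nu_s$ in total variation. This proves (ii). The proof of (i) is the same with one box, and the term $g(x-y)$ is then absent.
\end{proof}

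We can now prove the factorisation announced in the introduction.

\begin{lemma}\label{lem:factor}
Let $f$ be regular and $j\in\{1,2\}$. Let $\omega$ be a background, and let $\alpha_1,\dots,\alpha_j$ be occupation fields of intervals with lengths in $[n,8n]$. Suppose that $\omega,\alpha_1,\dots,\alpha_j$ are independent. Put $\delta^s_x=D_{\alpha_1}\cdots D_{\alpha_j}f^s_x(\omega)$. Then for $s<r$ and all $x,y$,
\begin{gather}
\E|\delta_x^{s+1}-\delta_x^s|\le C\rho^j\big(e^{-s^c}+N^{-c}\big),\label{e:tail}\\
\big|\E[\delta^r_x\delta^r_y]\big|\le C\big(\rho\,g(x-y)\big)^j\big(m^{(j)}(u)^2+\|x-y\|^{-c}\big).\label{e:factor}
\end{gather}
\end{lemma}

\begin{proof}
The variable $\delta_x^s$ is bounded by $Cs^2$, and vanishes unless $x\in\cN_s(\alpha_i)$ for every $i$. In the left-hand side of \eqref{e:tail}, replace the laws of $\omega$ and of the $\alpha_i$ using Lemmas \ref{lem:many}(i) and \ref{lem:one}(i). The error is at most $C\rho^jN^{-c}$, and what remains is at most $C\rho^j$ times the integral in \eqref{e:mecke}. This proves \eqref{e:tail}.

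By \eqref{e:hit} we have $\|\delta^1_x\|_{L^2}\le C\rho^{j/2}$. Summing the $L^2$ bounds that follow from \eqref{e:tail}, we obtain for $s\le r$
\begin{equation}\label{e:trunc}
\|\delta^s_x\|_{L^2}\le C\rho^{j/2},\qquad \|\delta^r_x-\delta^s_x\|_{L^2}\le C\rho^{j/2}\big(e^{-s^c}+N^{-c}\big).
\end{equation}
This gives \eqref{e:factor} when $R=\|x-y\|$ is bounded.

For large $R$, put $s=\min(r,\lfloor R^\eps\rfloor)$ with a small constant $\eps>0$. If $s<r$, then $R\le r^{1/\eps}=N^{o(1)}$, and \eqref{e:trunc} gives
\[ \big|\E[\delta^r_x\delta^r_y]-\E[\delta^s_x\delta^s_y]\big|\le C\rho^jR^{-2d}\le C\big(\rho\,g(x-y)\big)^jR^{-1}. \]
If $s=r$ this is trivial.

The product $\delta^s_x\delta^s_y$ is a function of the independent pairs $(\omega^x,\omega^y)$ and $(\alpha_i^x,\alpha_i^y)$. It vanishes if some $\alpha_i^x$ or $\alpha_i^y$ is zero. Replace the laws of these pairs one at a time using Lemmas \ref{lem:many}(ii) and \ref{lem:one}(ii), bounding the masses of the other pairs by \eqref{e:hit}. The resulting integral is a product of one factor for $x$ and one for $y$, and \eqref{e:deriv} identifies each factor:
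\[ \E[\delta^s_x\delta^s_y]=w_1\cdots w_j\,\big(2^{-j}m_s^{(j)}(u)\big)^2+O\Big(s^CR^{-c}\big(\rho\,g(x-y)\big)^j\Big). \]
Here $w_i\le C\rho\,g(x-y)$. Choose $\eps$ so small that $s^C\le R^{c/2}$. Finally, Lemma \ref{lem:smooth} gives $|m_s^{(j)}(u)-m^{(j)}(u)|\le C/R$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:var}}

Lemma \ref{lem:factor} controls the interaction between distant stretches. We also need to control the fluctuations that a stretch produces on its own. For this we use the bisection argument that Le Gall \cite{LG} applied to the range.

\begin{lemma}\label{lem:bisect}
Let $I$ be an interval with $n\le|I|\le8n$. Put $V=n$ if $d\ge4$ and $V=r^5n$ if $d=3$.\\
(i) We have $\Var\sum_x\ell_I(x)^2\le CV$.\\
(ii) Let $s\le r$, and let $\eta$ be a function of a field on $B_s$ with $|\eta|\le1$ and $\eta(0)=0$. Put $A(J)=\sum_x\eta(\ell_J^x)$. Then $\Var A(I)\le Cs^CV$. If $d\ge4$ and $\E\sum_x|\eta(\ell_I^x)|\le\eps n$ for some $\eps\in[1/N,1]$, then $\Var A(I)\le Cs^C\eps^{1/4}n$.
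\end{lemma}

\begin{proof}
We start with (ii). The variable $A(J)$ is a function of the increments of the walk inside the interval $J$. Hence disjoint intervals give independent variables. Given $1\le b\le N$, bisect $I$ repeatedly until the pieces have length of order $b$. When $J$ is split into $J'$ and $J''$,
\[ |A(J)-A(J')-A(J'')|\le3\,|\cN_s(\ell_{J'})\cap\cN_s(\ell_{J''})|. \]
In the generation where the pieces have length of order $a$, there are $O(n/a)$ such corrections, and they are independent. By Lemma \ref{lem:inter}, their sum has standard deviation at most $Cs^{2d}\sqrt{n/a}\,\psi(a)$. Summing over generations, the total correction has variance at most $Cs^Cnb^{-1/2}$ if $d\ge4$, and at most $Cs^Cr^4n\log^2N$ if $d=3$.

Each final piece has $|A(J)|\le Cs^db$, so taking $b=1$ gives $\Var A(I)\le Cs^CV$. The same argument proves (i), where the corrections are $2\sum_x\ell_{J'}(x)\ell_{J''}(x)$.

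For the last claim take $b=\eps^{-1/2}$. For a final piece $J$, let $A^*_J$ be the sum of $|\eta(\ell_I^x)|$ over $x\in\cN_s(\ell_J)\setminus\cN_s(\ell_{I\setminus J})$. Then
\[ |A(J)|\le A_J^*+|\cN_s(\ell_J)\cap\cN_s(\ell_{I\setminus J})|,\qquad A^*_J\le Cs^db,\qquad\sum_J\E A_J^*\le\eps n. \]
By Lemma \ref{lem:inter}, $\sum_J\E A(J)^2\le Cs^C(b\eps n+nb^{-1/2})\le Cs^C\eps^{1/4}n$.
\end{proof}

Let $\Delta_i$ be the identity minus the expectation over $\zeta_i$. These operators are commuting orthogonal projections. The Hoeffding decomposition \cite{ES} writes a function of $\zeta_0,\dots,\zeta_S$ as an orthogonal sum over subsets of $\{0,\dots,S\}$, and $\Delta_i$ keeps the subsets that contain $i$. A non-empty subset either lies in five consecutive integers, or contains two integers at least five apart. Therefore
\begin{align}
\Var F&\le\sum_i\E(\Delta_iF)^2,\label{e:es1}\\
\Var F&\le\sum_i\Var\E[F\mid\zeta_i,\dots,\zeta_{i+4}]+\sum_{i'\ge i+5}\E(\Delta_i\Delta_{i'}F)^2.\label{e:es2}
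\end{align}
Dependence between adjacent stretches will produce errors of total size
\begin{equation}\label{e:junction}
r^CS\psi(n)^2=\begin{cases}N^{3+o(1)}&\text{if }d=3,\\ N^{d-1+o(1)}&\text{if }d\ge4,\end{cases}
\end{equation}
which is below all the bounds we claim.

\begin{proof}[Proof of Proposition \ref{prop:var}(i)]
Apply \eqref{e:es1} to $F_\chi=\sum_x\chi(x)f_x^r$. Fix $i$ and put $\alpha=\ell_i+\ell_{i+1}$. Since $\ell-\alpha$ does not depend on $\zeta_i$,
\[ \E(\Delta_iF_\chi)^2\le\E\big(D_\alpha F_\chi(\ell-\alpha)\big)^2. \]
The background $\omega=\ell-\alpha-\ell_{i-1}-\ell_{i+2}$ is independent of $\alpha$. Replacing $\ell-\alpha$ by $\omega$ affects only the terms with $x\in\cN_r(\alpha)\cap\cN_r(\ell_{i-1}+\ell_{i+2})$. By Lemma \ref{lem:inter}, this costs at most $r^C\psi(n)$ in $L^2$. Now \eqref{e:factor} with $j=1$ gives
\[ \Var F_\chi\le CS\rho N^d\sum_xg(x)\|x\|^{-c}+r^CS\psi(n)^2\le N^{d+2-c+o(1)}.\qedhere \]
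\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:var}(ii)]
We bound the two sums in \eqref{e:es2}.

\emph{The second sum.} Fix $i'\ge i+5$, and put $\alpha_1=\ell_i+\ell_{i+1}$ and $\alpha_2=\ell_{i'}+\ell_{i'+1}$. The projection $\Delta_i\Delta_{i'}$ annihilates $F(\ell-\alpha_1)$, $F(\ell-\alpha_2)$ and $F(\ell-\alpha_1-\alpha_2)$. Hence
\[ \E(\Delta_i\Delta_{i'}F)^2\le\E\big(D_{\alpha_1}D_{\alpha_2}F(\ell-\alpha_1-\alpha_2)\big)^2. \]
Remove also the stretches $i-1$, $i+2$, $i'-1$ and $i'+2$, and call the remaining background $\omega$. Then $\omega,\alpha_1,\alpha_2$ are independent.

Let $X=\cN_r(\alpha_1)\cap\cN_r(\ell_{i-1}+\ell_{i+2})$. Passing to $\omega$ affects only the terms with $x\in X\cap\cN_r(\alpha_2)$, and those in the corresponding set with $i$ and $i'$ exchanged. Since $X$ is independent of $\alpha_2$, \eqref{e:hit} and Lemma \ref{lem:inter} give
\[ \E|X\cap\cN_r(\alpha_2)|^2\le\E\big[|X|\,|X\cap\cN_r(\alpha_2)|\big]\le Cr^d\rho\,\E|X|^2\le r^C\rho\,\psi(n)^2. \]
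Summed over $i$ and $i'$, this is an error of the size \eqref{e:junction}. By \eqref{e:factor} with $j=2$, the rest of the second sum is at most
\[ CN^d\sum_xg(x)^2\big(m''(u)^2+\|x\|^{-c}\big). \]
If $d\ge5$, this is $O(N^d)$. If $m''(u)=0$, it is $O(N^4)$ for $d=4$ and at most $N^{4-c+o(1)}$ for $d=3$.

\emph{The first sum.} Fix $i$, and put $\alpha=\ell_i+\dots+\ell_{i+5}$ and $\omega=\ell-\alpha-\ell_{i-1}-\ell_{i+6}$. The variable $F(\ell-\alpha)$ is independent of $\zeta_i,\dots,\zeta_{i+4}$, so we may replace $F$ by $D_\alpha F(\ell-\alpha)$. As in (i), we may then replace this by $D_\alpha F(\omega)$, at a total cost \eqref{e:junction}.

The field $\alpha$ is determined by $\zeta_{i-1},\dots,\zeta_{i+5}$. The background $\omega$ is independent of these variables and has a translation invariant law. So it is enough to bound the variance of
\[ \E[D_\alpha F(\omega)\mid\alpha]=\sum_{s=1}^{r}\sum_x\eta_s(\alpha(x+\cdot)),\qquad\eta_s(\beta)=\E\,D_\beta(f^s-f^{s-1})(\omega), \]
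where $f^0=0$. The function $\eta_s$ depends only on the field in $B_s$, vanishes at $0$, and is bounded by $Cs^2$. By \eqref{e:tail} with $j=1$ (or by \eqref{e:hit} if $s=1$),
\[ \E\sum_x|\eta_s(\alpha(x+\cdot))|\le Cn\big(e^{-s^c}+N^{-c}\big). \]
If $d\ge4$, Lemma \ref{lem:bisect}(ii) bounds the standard deviation of $\E[D_\alpha F(\omega)\mid\alpha]$ by
\[ C\sqrt n\sum_{s\le r}s^C\big(e^{-s^c}+N^{-c}\big)^{1/8}\le C\sqrt n. \]
If $d=3$, it gives the bound $r^C\sqrt n$. Squaring and summing over $i$, we get $O(N^d)$ and $N^{3+o(1)}$ respectively.
\end{proof}

\subsection{Proof of Proposition \ref{prop:quad}}

\emph{Covariances.} Let $k$ range over $[-N/2,N/2)^d\cap\Z^d$. The functions $N^{-d/2}e_k$ form an orthonormal basis for $\langle a,b\rangle=\sum_xa(x)b(x)$. They are eigenfunctions of the walk, with eigenvalues $\mu_k=\frac12+\frac1{2d}\sum_i\cos(2\pi k_i/N)$. Put $\bar\ell_J=\ell_J-|J|N^{-d}$. For an interval $J$ of length at least $n$, the covariance operator of $\bar\ell_J$ is diagonal in this basis. Its entry at $k\ne o$ is
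\begin{equation}\label{e:cov}
N^{-d}\sum_{t,t'\in J}\mu_k^{|t-t'|}=|J|N^{-d}\gamma_k\big(1+O(1/r)\big),
\end{equation}
where
\[ \gamma_k=\frac{1+\mu_k}{1-\mu_k}=\frac{2dN^2}{\pi^2|k|^2}+O(1). \]
Put $\Gamma=\sum_{k\ne o}(2u\gamma_k)^2$. Then $\Gamma$ is of order $N^4$ if $d=3$, and $2\Gamma\sim(32u/\pi)^2N^4\log N$ if $d=4$.

\emph{Linear statistics.} Let $K=\lfloor\log N\rfloor$ and $S'=\lfloor(S-1)/K\rfloor$. For $1\le j\le S'$, let $J_j$ be the union of the stretches $I_i$ with $(j-1)K<i<jK$, and put $a_j=\bar\ell_{J_j}$. Under $\widetilde\P$ the $a_j$ are independent, identically distributed and centred. Their coordinates $\widehat a_j(k)$ are bounded by $2KnN^{-d/2}=o(N)$. By \eqref{e:cov} and Lindeberg's theorem, jointly in $k$,
\begin{equation}\label{e:lin}
N^{-1}\sum_j\widehat a_j(k)\ \Rightarrow\ \frac{2\sqrt{ud}}{\pi|k|}\,\xi_k.
\end{equation}
Only $o(S)$ stretches are left out. By \eqref{e:product} and \eqref{e:cov}, their contribution to $\widehat\ell(k)$ has variance $o(N^2)$. This proves the first claim.

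\emph{Reduction of $Q$.} Let $d\in\{3,4\}$. Up to an additive constant, $Q=\sum_{i,i'}X_{ii'}$ with $X_{ii'}=\langle\bar\ell_i,\bar\ell_{i'}\rangle$. The terms with $|i-i'|\le1$ form a finitely dependent sequence. By Lemmas \ref{lem:bisect}(i) and \ref{lem:inter}, their sum has variance at most $CSV=o(\Gamma)$.

The terms with $|i-i'|\ge2$ are centred, and $\E X_{ii'}^2\le C\Gamma/S^2$ by \eqref{e:cov}. Two such terms are uncorrelated unless each index of either term is within distance one of an index of the other. So each term is correlated with a bounded number of others, and any $o(S^2)$ of them have a sum of variance $o(\Gamma)$. We discard the terms that involve a stretch that was left out, or two stretches of the same $J_j$. This gives
\[ \E\big(Q-\E Q-Q'\big)^2=o(\Gamma),\qquad Q'=2\sum_{j<j'}\langle a_j,a_{j'}\rangle,\qquad\Var Q'\sim2\Gamma. \]

\emph{The case $d=3$.} We have
\[ Q'=\sum_{k\ne o}\Big[\Big(\sum_j\widehat a_j(k)\Big)^2-\sum_j\widehat a_j(k)^2\Big]. \]
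The terms with $|k|>K_0$ have total variance at most $C\sum_{|k|>K_0}\gamma_k^2\le CN^4/K_0$. For fixed $k$, the variable $N^{-2}\sum_j\widehat a_j(k)^2$ is a sum of independent, uniformly small, non-negative terms. It therefore converges in probability to the limit $12u/(\pi^2|k|^2)$ of its mean. The claim follows from \eqref{e:lin} on letting $K_0\to\infty$.

\emph{The case $d=4$.} By Hall's central limit theorem for degenerate $U$-statistics \cite[Theorem 1]{Ha}, we have $Q'/\sqrt{\Var Q'}\Rightarrow\xi$ provided that
\[ \frac{\operatorname{tr}\mathsf C^4+\E\langle a_1,a_2\rangle^4/S'}{(\operatorname{tr}\mathsf C^2)^2}\to0, \]
where $\mathsf C$ is the covariance operator of $a_1$. By \eqref{e:cov}, $\operatorname{tr}\mathsf C^4/(\operatorname{tr}\mathsf C^2)^2\le C\max_k\gamma_k^2/\Gamma\to0$, and $\operatorname{tr}\mathsf C^2\ge1$. Ordering four times and using \eqref{e:green}, we find
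\[ \E\langle\ell_{J_1},\ell_{J_2}\rangle^4=\sum_{x_1,\dots,x_4}\Big(\E\prod_{i=1}^4\ell_{J_1}(x_i)\Big)^2\le CK^8\rho^2N^4\Big(\sum_xg(x)^2\Big)^3=N^{o(1)}. \]
Centring changes the inner product by $|J_1|^2N^{-4}=N^{o(1)}$. Since $S'=N^{2-o(1)}$, the condition holds. \qed

\subsection{Proof of Proposition \ref{prop:clt}}

The use of second differences in part (i) is in the spirit of Chatterjee's method \cite{Ch}.

\begin{proof}[Proof of (i)]
Let $\sigma^2=\Var F$, and let $\zeta'$ be an independent copy of $\zeta$. Let $\cG_i$ be generated by $\zeta'$ and $\zeta_0,\dots,\zeta_i$. Put
\[ M_i=\E[F\mid\cG_i]-\E[F\mid\cG_{i-1}],\qquad Z=\sum_{i=0}^SM_i^2. \]
A change of $\zeta_i$ affects at most $Cr^dn$ terms of $F$, so $|M_i|\le N^{2+o(1)}=o(\sigma)$. Also $\E Z=\sigma^2$. By the martingale central limit theorem \cite{Mc}, it suffices to show that $\Var Z=o(\sigma^4)$.

A superscript $(j)$ will mean that $\zeta_j$ is replaced by $\zeta'_j$. Put $a_{ij}=|M_i-M_i^{(j)}|$, and let $\Lambda$ be the largest row or column sum of this matrix. We have $Z-Z^{(j)}\le2\sum_i|M_i|a_{ij}$. The Efron--Stein inequality and Cauchy--Schwarz give
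\begin{equation}\label{e:schur}
\Var Z\le\sum_j\E(Z-Z^{(j)})_+^2\le4\,\E[\Lambda^2Z].
\end{equation}

Now $a_{ij}=0$ for $j>i$, and $a_{ij}\le N^{2+o(1)}$ for $j=i-1,i$. Let $j\le i-2$, and put
\[ \alpha_i=\ell_i+\ell_{i+1},\qquad X_{ij}=|\cN_r(\alpha_i)\cap\cN_r(\alpha_j+\alpha_j^{(j)})|. \]
Up to an error of at most $Cr^2X_{ij}$, the difference $F-F^{(j)}$ equals $F(\ell-\alpha_i)-F(\ell^{(j)}-\alpha_i)$, which does not depend on $\zeta_i$. Hence
\[ a_{ij}\le Cr^2\big(\E[X_{ij}\mid\cG_i]+\E[X_{ij}\mid\cG_{i-1}]\big). \]
Every row and column sum of $(X_{ij})$ is at most $r^Cn\max(\ell+\sum_j\alpha_j^{(j)})$. The sum of $\alpha_j^{(j)}$ over even $j$ has the law of $\ell$, and so does the sum over odd $j$. By \eqref{e:max}, all these row and column sums have $L^p$ norm at most $N^{2+o(1)}$, for every fixed $p$.

The same bound follows for the row and column sums of $(a_{ij})$. For sums over $j$ we use Jensen's inequality. For sums over $i$ we use the dual form of Doob's inequality \cite{Bu}: if $X_i\ge0$, then $\|\sum_i\E[X_i\mid\cG_i]\|_{L^p}\le C_p\|\sum_iX_i\|_{L^p}$. Thus $\P[\Lambda>N^{9/4}]$ is negligible. By \eqref{e:schur}, $\Var Z\le4N^{9/2}\sigma^2+o(1)=o(\sigma^4)$.
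\end{proof}

\begin{proof}[Proof of (ii)]
Let $(X_j)$ be the simple random walk obtained by deleting the holding steps of $Y$. Both observables depend only on the trace. Let $F_j$ be the value of $F$ for the trace $\{X_0,\dots,X_j\}$. Then $F=F_\Pi$, where $\Pi$ is Binomial$(T-1,\frac12)$ and independent of $X$. If $\Pi'$ is Binomial$(T-2,\frac12)$ and independent of $X$, then
\[ \Var F\ge\frac{\operatorname{Cov}(F,\Pi)^2}{\Var\Pi}=\frac{T-1}4\big(\E[F_{\Pi'}-F_{\Pi'+1}]\big)^2. \]
A further step cannot increase any term $f^r_x$, and it sets the term at the new position to zero. Reversing time, we get
\[ \E[F_{\Pi'}-F_{\Pi'+1}]\ge\P_e[f^r_o(\ell)=1], \]
where $e$ is a neighbour of $o$.

Under $\P_e$, the first $\lfloor\sqrt N\rfloor$ steps are those of a walk on $\Z^d$. By \eqref{e:green}, the walk then avoids $B_r$ until time $n$ with probability $1-o(1)$. Up to a negligible error, from time $n$ on it is stationary and independent of the first $\lfloor\sqrt N\rfloor$ steps. By Lemma \ref{lem:many}(i), it is therefore enough to prove the following, with $\mathcal R$ the range of an independent walk on $\Z^d$ from $e$. With positive probability, $o$ lies in $\cV^u\setminus\mathcal R$ in case (V), and in an infinite component of $\cV^u\setminus\mathcal R$ in case (G).

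The first statement is clear. For the second, $0<\theta(u)<1$ and symmetry imply that, with positive probability, $o$ is in an infinite component of $\cV^u$ while some trajectory visits $e$. By the Mecke formula, $o$ is then in an infinite vacant component with positive probability after an independent trajectory through $e$ is added. From its first visit to $e$ onwards, this trajectory is a random walk, and the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:giant}}

Call $x\in\T_N$ \emph{good} if both of the following hold:
\begin{itemize}
\item $\cV_N\cap B_r(x)$ has a component of diameter at least $r/5$;
\item any two components of $\cV_N\cap B_{2r}(x)$ of diameter at least $r/5$ are connected in $\cV_N\cap B_{4r}(x)$.
\end{itemize}
Put $L=\lfloor N^{1/d}\rfloor$ and $E=B_L(Y_0)\cup B_L(Y_{T-1})$, so that $|E|\le CN$. The error in Lemma \ref{lem:many} is too large for a union bound over $x$, so we make a multiplicative comparison instead.

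\begin{lemma}\label{lem:good}
If $u<u_*$, then $\P[x\notin E,\ x\text{ is not good}]$ is negligible.
\end{lemma}

\begin{proof}
Write $B=B_{4r}(x)$, $\esc(z)=\esc_{4r}(z-x)$ and $q=\frac12\cpty(B_{4r})N^{-d}$. Let $\bar e$ be $\esc$ normalised to a probability measure, and let $H$ be the entrance time of $B$.

\emph{Step 1: the entrance time and place.} By reversibility, for $z\in B$,
\[ \P[H=t,Y_t=z]=N^{-d}\,\P_z[Y_1,\dots,Y_t\notin B]. \]
A visit to $B$ between times $\sqrt N$ and $n$ has probability $O(N^{-c})$, and the walk has mixed by time $n$. Also $\P[t-n<H<t]=O(N^{-c})$. Hence, for $t\ge n$,
\begin{equation}\label{e:entr}
\P[H=t,Y_t=z]=N^{-d}\big(\esc(z)\,\P[H\ge t]+O(N^{-c})\big).
\end{equation}
Summing over $z$ gives $\P[H\ge t+1]=(1-q)\P[H\ge t]+O(N^{-d-c})$. We iterate this from $t=n$ to $t=N^d$, where $(1-q)^t$ is negligible, and then sum \eqref{e:entr} over the same range. Uniformly in $t\ge0$ and $z$, this yields
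\begin{equation}\label{e:exp}
\P[H\ge t]=(1-q)^t+O(N^{-c}),\qquad\P[Y_H=z]=\bar e(z)+O(N^{-c}).
\end{equation}
For $y\notin B_L(x)$ we have $\P_y[H<n]=O(N^{-c})$ by \eqref{e:green}. So \eqref{e:exp} also holds under $\P_y$. On the inner boundary of $B$ we have $\esc(z)\ge c/r$, by the gambler's ruin estimate. Therefore
\[ \P_y[Y_H=z]\le(1+N^{-c})\,\bar e(z). \]

\emph{Step 2: the excursions.} Suppose that $Y_0\notin B_L(x)$. Consider the successive excursions of the walk from an entrance to $B$ until the next exit from $B_L(x)$, and let $\tau_1,\tau_2,\dots$ be their traces in $B$. Let $\pi$ be the law of the trace in $B$ of a walk on $\Z^d$ started from $\bar e$. After leaving $B_L(x)$, that walk returns to $B$ with probability $O(N^{-c})$. By Step 1, the conditional law of each $\tau_j$ given the earlier ones is thus at most $(1+N^{-c})\pi$.

Fix $u<u_1<u_2<u_*$ and put $j_0=\lfloor u_1\cpty(B_{4r})\rfloor=N^{o(1)}$. The law of $(\tau_1,\dots,\tau_{j_0})$ is then at most $2\pi^{\otimes j_0}$.

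Let $\kappa$ be the number of excursions begun before time $T$. By \eqref{e:exp}, we have $\E_ye^{-\beta qH}=(1+\beta)^{-1}+o(1)$ for fixed $\beta>0$, uniformly in $y\notin B_L(x)$. Apply this to the waiting times before the excursions. If $\beta$ is small, then
\[ \P[\kappa>j_0\mid Y_0\notin B_L(x)]\le e^{\beta qT}\big((1+\beta)^{-1}+o(1)\big)^{j_0}\le e^{-cr}, \]
because $qT\le u\cpty(B_{4r})$.

\emph{Step 3: conclusion.} If $x\notin E$, no excursion is in progress at time $T-1$, so $\cV_N\cap B=B\setminus\bigcup_{j\le\kappa}\tau_j$. It is therefore enough to show that, under $\pi^{\otimes j_0}$ and outside a negligible event, $x$ is good for each of the vacant sets $B\setminus\bigcup_{i\le j}\tau_i$, $0\le j\le j_0$.

In the interlacement, the traces in $B$, taken in order of level, are independent with law $\pi$. Their levels form a Poisson process of rate $\cpty(B_{4r})$. Outside a negligible event, at least $j_0$ of the levels are below $u_2$. Each of the above sets is then of the form $\cV^v\cap B$ with $v\le u_2$, and contains $\cV^{u_2}\cap B$. Now apply Theorem \ref{thm:input} with $v_0=u_2$, using (b) with $s=r$ and (c) with $s=2r$.
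\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:giant}]
By Lemma \ref{lem:good}, we may assume that every $x\notin E$ is good.

The set $\T_N\setminus E$ is connected. To see this, choose for each direction a coordinate hyperplane that misses $E$; these hyperplanes form a connected set. A point outside $E$ is kept out of each of the two cubes by a single coordinate. Since $d\ge3$, it can reach one of the hyperplanes by changing a third coordinate.

If $x$ and $x'$ are neighbouring good sites, their components of diameter at least $r/5$ in $B_r(x)$ and $B_r(x')$ are connected, because both lie in $B_{2r}(x)$. So all these components, for $x\notin E$, belong to one component $\cC$ of $\cV_N$. Put $A=\{x:f_x^r(\ell)=1\}$. The second property of good sites gives $A\setminus E\subset\cC$.

Every vacant component with more than $|B_r|$ points is contained in $A$. Hence the components other than $\cC$ have at most $b=\max(|E|,|B_r|)\le CN$ points. If $|\cC|>b$, then $\cC_N=\cC$ and $A\setminus E\subset\cC_N\subset A$. Otherwise both $\cC_N$ and $A$ have at most $2b$ points.
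\end{proof}

\end{document}
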